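\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\Sigma^{\rm sub}}

\begin{document}
\title{\bf Absolutely Continuous Spectrum for Subcritical Quasi-periodic Schr\"odinger Operators in the Whole Exponential Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Liu and Yuan proved that $H_{\lambda v,\alpha,\theta}$ has purely absolutely continuous spectrum for small $\lambda$ when $0<\beta(\alpha)<\infty$ and $v$ is analytic in a strip of width $C\beta(\alpha)$. We prove absolute continuity on the whole subcritical spectrum, for every phase, every analytic $v$ and every $0<\beta(\alpha)\le\infty$. The potential only has to be quasi-periodic near $+\infty$, so half-line operators and interfaces are included. We also show that the spectral measures of periodic approximants converge in total variation, and we give an explicit bound on $\lambda$ whose dependence on the strip has the optimal order. Finally, for every $\alpha$ with $\beta(\alpha)>0$, no smallness condition in a Gevrey norm excludes singular spectrum.
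\end{abstract}

\section{Introduction and the Main results}

This paper concerns the spectral type of the operator on $\ell^2(\Z)$ given by
\begin{equation}
(H_{v,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n .
\end{equation}
Here $v$ is a real analytic function on $\T=\R/\Z$, the frequency $\alpha$ is irrational unless written as a fraction, and $\theta$ is the phase. The spectrum $\Sigma=\Sigma_{v,\alpha}$ is the same for all $\theta$. A coupling constant is introduced by replacing $v$ with $\lambda v$. The potential $2\lambda\cos2\pi x$ defines the almost Mathieu operator (AMO).

At zero coupling the spectrum is purely absolutely continuous, and one asks how far this persists. A sufficient bound on $|\lambda|$ is called perturbative if it depends on $\alpha$, and non-perturbative if it does not.

We need two notions. The first is
\[
\beta(\alpha)=\limsup_{n\to\infty}q_n^{-1}\ln q_{n+1},
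\]
where $p_n/q_n$ are the convergents of $\alpha$. The exponential regime is $\beta(\alpha)>0$. The second is due to Avila \cite{A3}. An energy $E\in\Sigma$ is \emph{subcritical} if its Lyapunov exponent vanishes at all complex phases close to the real axis (see Section 2.1). We write $\sub$ for the set of these energies.

Eliasson \cite{E} proved perturbative absolute continuity for Diophantine frequencies. Bourgain and Jitomirskaya \cite{BJ} made the bound non-perturbative for almost every phase, and Avila and Jitomirskaya \cite{AJ} did so for every phase. Avila \cite{A1} extended this to $\beta(\alpha)=0$.

In the exponential regime, the AMO with $|\lambda|<1$ was treated by Avila and Damanik \cite{AD} for almost every phase and by Avila \cite{A1} for every phase. For general $v$ and every phase, Liu and Yuan \cite{LY} assume that $\beta<\infty$, that $v$ is analytic in $|\Im z|<C\beta$, and that $|\lambda|<\lambda_0(v,\beta)$.

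Avila \cite{A2,A4} proved that subcritical energies are almost reducible. With \cite{AFK} and Kotani theory, this gives absolute continuity on $\sub$ for almost every phase. The statement for every phase belongs to his announced sequel to \cite{A2} and is sometimes quoted, but we know of no written proof for $\beta>0$. Our main theorem proves it, for a much larger class of operators.

\begin{theorem}\label{T1}
Let $v$ be real analytic, $0<\beta(\alpha)\le\infty$ and $\theta\in\R$. Let $H$ be a discrete Schr\"odinger operator on $\Z$, or on a half-line $\{n\ge n_-\}$, whose bounded real potential $V$ satisfies
\[
V(n)=v(\theta+n\alpha)\quad\text{for all sufficiently large positive }n .
\]
Then the spectral measures of $H$ are absolutely continuous on $\sub_{v,\alpha}$.
\end{theorem}

Thus the theorem covers $H_{v,\alpha,\theta}$, its finitely supported perturbations, every half-line boundary condition, and an arbitrary medium on the left. These do not follow from absolute continuity for $H_{v,\alpha,\theta}$ by a general principle, since singular spectrum is unstable under rank one perturbations.

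Let $\mu_{v,\alpha,\theta}$ be the spectral measure defined in Section 2.3. The proof also shows that rational approximants converge in total variation, and not just weakly.

\begin{theorem}\label{T2}
Let $\gamma>0$, and let $p/q$ run through an infinite sequence of convergents of $\alpha$ with $|q\alpha-p|\le e^{-\gamma q}$. Then every compact $\mathcal K\subset\sub_{v,\alpha}$ has a neighborhood $\mathcal U$ in $\R$ such that
\[
\lim_{q\to\infty}\ \sup_{\theta}\ |\mu_{v,\alpha,\theta}-\mu_{v,p/q,\theta}|(\mathcal U)=0 .
\]
\end{theorem}

For $v$ bounded and holomorphic in $|\Im z|<h$, put
\[
\osc_h v=\sup\{|v(z)-v(x)|:\ |\Im z|<h,\ x\in\R\}.
\]

\begin{theorem}\label{T3}
If $|\lambda|\osc_h v<4\sinh^2(\pi h)$, then $\sub_{\lambda v,\alpha}=\Sigma_{\lambda v,\alpha}$. Consequently $H_{\lambda v,\alpha,\theta}$ has purely absolutely continuous spectrum for all $\theta$ and all $\alpha$ with $0<\beta(\alpha)\le\infty$.
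\end{theorem}

For the AMO the condition reads $|\lambda|<\tanh^2(\pi h)$, and letting $h\to\infty$ gives the optimal range $|\lambda|<1$. Our method does not apply when $\beta=0$. Using \cite{A1} for that case, one gets a single $\lambda_0(v)>0$ that works for all frequencies and all phases.

The last theorem shows that the hypotheses on $v$ cannot be relaxed much. For an increasing subadditive $\Lambda:[0,\infty)\to[0,\infty)$ with $\Lambda(0)=0$, let $\|v\|_\Lambda=\sum_k|\hat v_k|e^{\Lambda(|k|)}$. Call $v$ \emph{singular at $\alpha$} if the Lyapunov exponent is positive on an open interval that meets $\Sigma_{v,\alpha}$. In that case $H_{v,\alpha,\theta}$ has singular spectrum for every $\theta$ (Lemma \ref{Lac}).

\begin{theorem}\label{T4}
In each of the following cases there is an entire periodic potential $v$ that is singular at $\alpha$ and obeys the stated bound.
\begin{enumerate}
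\item[\rm(i)] $\|v\|_\Lambda<\eps$, where $\eps>0$ is arbitrary, $\Lambda(k)=rk^\kappa$ with $r>0$ and $0<\kappa<1$, and $\limsup q_n^{-\kappa}\ln q_{n+1}>r/(1-\kappa)$. This includes every $\alpha$ with $\beta(\alpha)>0$.
\item[\rm(ii)] $\|v\|_\Lambda<\eps$, where $\eps>0$ is arbitrary, $\Lambda(k)=o(k)$, and $0<\alpha<\alpha_0(\Lambda,\eps)$.
\item[\rm(iii)] $\osc_hv\le Ch^2$, where $0<h<c$ and $0<\alpha<\alpha_0(h)$, with absolute constants $C,c>0$.
\end{enumerate}
\end{theorem}

By (iii), the bound in Theorem \ref{T3} has the right order as $h\to0$. Wang and You \cite{WY} prove pure absolute continuity for potentials that are small in the Gevrey norm of (i) when $\ln q_{n+1}=O(q_n^{\kappa'})$ for some $\kappa'<\kappa$. So (i) shows that $\kappa$ is the critical exponent. Gevrey counterexamples to non-perturbative absolute continuity were announced by Avila and Krikorian \cite{AK}, and the discovery of the phenomenon is theirs. We have not seen their construction. Part (ii) applies to all sublinear weights, including quasi-analytic ones.

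Our proof of Theorem \ref{T1} bounds the absolutely continuous mass from below by comparison with periodic operators, a strategy taken from \cite{AD,A1}. Conjugating a periodic approximant to rotations and then applying \cite{AFK} is Avila's idea \cite{A2}. In place of the cancellation argument of \cite{A1}, we use two consequences of the identity (\ref{magic}) below. The good energies have nearly the same quasi-momenta in all bands, which gives a mass estimate at each individual phase (Lemma \ref{Lmass}). Also, the mass near the band edges is small whatever the potential on the left (Lemma \ref{Ledge}).

\section{Preliminaries}

\subsection{Cocycles}
A cocycle is a pair $(\alpha,A)$ with $A:\T\to\SL(2,\C)$ analytic. It is real if $A$ is real on $\R$. We put
\[
A_n(z)=A(z+(n-1)\alpha)\cdots A(z),\qquad L(\alpha,A)=\lim_{n\to\infty}\frac1n\int_\T\ln\|A_n(x)\|\,dx .
\]
The cocycle is bounded if $\sup_{n\ge0,x\in\T}\|A_n(x)\|<\infty$. It is uniformly hyperbolic if $\|A_n(x)\|\ge ce^{cn}$ for some $c>0$, all $n\ge0$ and all $x\in\T$. We write $\|A\|_h$ for the supremum of $\|A\|$ on $|\Im z|<h$, and $\|A\|_0$ for the supremum on $\R$. The rotation by the angle $2\pi t$ is $R_t$, and $\|t\|_\T=\operatorname{dist}(t,\Z)$. Matrices act on the Riemann sphere by M\"obius maps.

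The Schr\"odinger cocycle at energy $E$ is
\[
A(z)=\begin{pmatrix}E-v(z)&-1\\1&0\end{pmatrix}.
\]
Let $L(E,y)=L(\alpha,A(\cdot+iy))$. An energy $E\in\Sigma$ is subcritical if $L(E,y)=0$ for all small $|y|$.

\subsection{The rotation number}
A real cocycle homotopic to a constant has a rotation number $\rho(\alpha,A)\in\T$ \cite{H,JM}. It is unchanged by conjugacies $A\mapsto B(\cdot+\alpha)^{-1}AB$ with $B:\T\to\SL(2,\R)$ homotopic to a constant. Moreover
\[
\rho(q\alpha,A_q)=q\rho(\alpha,A),\quad \rho(\alpha,R_{\phi(\cdot)})=\int_\T\phi,\quad \|\rho(\alpha,A)-t\|_\T\le C\|A-R_t\|_0 .
\]
For Schr\"odinger cocycles we write $\rho(E)\in[0,\frac12]$. This function is continuous and non-increasing.

\subsection{Spectral measure and the integrated density of states}
Let $H$ be a bounded Schr\"odinger operator on $\Z$, or on $\{n\ge n_-\}$ with $n_-\le-1$. Its spectral measure $\nu$ is the sum of those of the basis vectors $e_{-1}$ and $e_0$, which form a cyclic pair. It has mass $2$.

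Let $H^+$ and $H^-$ be the restrictions of $H$ to $n\ge0$ and $n\le-1$. For $\Im E>0$ put
\[
m_+=\langle(H^+-E)^{-1}e_0,e_0\rangle,\quad m_-=\langle(H^--E)^{-1}e_{-1},e_{-1}\rangle,\quad s_\pm=\frac{1+im_\pm}{1-im_\pm}.
\]
Then $|s_\pm|<1$. We use the same letters for the boundary values, which exist for almost every real $E$. The Borel transform of $\nu$ is
\[
\frac{m_++m_-}{1-m_+m_-}=i\,\frac{1-s_+s_-}{1+s_+s_-}.
\]
Hence
\begin{equation}\label{dens}
\frac{d\nu_{\rm ac}}{dE}=P(s_+s_-),\qquad P(s)=\frac{1-|s|^2}{\pi|1+s|^2}.
\end{equation}
Let $d$ be the hyperbolic distance in the unit disc. Harnack's inequality gives
\begin{equation}\label{harn}
P(st)\le e^{d(s,s')}P(s't)\qquad(|s|,|s'|<1,\ |t|\le1).
\end{equation}

For $H=H_{v,\alpha,x}$ we write $\mu_x=\mu_{v,\alpha,x}$ and $s_\pm(x,E)$. The functions $w_+=-m_+$ and $w_-=-1/m_-$ take values in the lower and the upper half-plane respectively, and $A(x)\cdot w_\pm(x)=w_\pm(x+\alpha)$. The density of states is the measure $N=\frac12\int_\T\mu_x\,dx$, and $N(-\infty,E]=1-2\rho(E)$.

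\subsection{Periodic operators}
A tilde refers to the frequency $p/q$, in lowest terms. The following facts are standard Floquet theory \cite{S}. Let $\Delta(E,x)=\operatorname{tr}\tilde A_q(x)$, which is $1/q$-periodic in $x$. Let $\Theta(E,x)$ be the difference of the two off-diagonal entries of $\tilde A_q(x)$.

The measure $\tilde\mu_x$ is absolutely continuous and is carried by the $q$ bands where $|\Delta|\le2$. Where $|\Delta|<2$, the functions $\tilde w_\pm$ extend continuously to real $E$ and are the two complex conjugate fixed points of $\tilde A_q(x)$. There $\tilde s_-=-\overline{\tilde s_+}$, and the density of $\tilde\mu_x$ is
\begin{equation}\label{g}
g(x,E)=\frac1\pi\,\frac{1+|\tilde s_+|^2}{1-|\tilde s_+|^2}=\frac{|\Theta|}{\pi\sqrt{4-\Delta^2}}\ge\frac1\pi .
\end{equation}
Write $\Delta=2\cos2\pi\varphi$ with $\varphi\in[0,\frac12]$. Then $E\mapsto\varphi$ maps each band homeomorphically onto $[0,\frac12]$, and
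\begin{equation}\label{gbar}
\bar g(x,E):=\frac1{2q}\sum_{j=0}^{q-1}g\Big(x+\frac jq,E\Big)=\frac{|\partial_E\Delta|}{\pi q\sqrt{4-\Delta^2}}=\frac2q|\partial_E\varphi|\ge\frac1{2\pi}.
\end{equation}
Finally, substituting the operator into its own discriminant gives
\begin{equation}\label{magic}
\Delta(H_{v,p/q,x},x)\,e_n=e_{n+q}+e_{n-q}.
\end{equation}
So the image of $\tilde\mu_x$ under $\Delta$ is twice the arcsine law. That is,
\begin{equation}\label{push}
\tilde\mu_x\{E:\varphi\in\Gamma\}=4|\Gamma|\qquad\text{for Borel }\Gamma\subset[0,\tfrac12].
\end{equation}

\section{Some known results}

\begin{lemma}[\cite{GP,A1}; \cite{LS}]\label{Lac}
For every $x$, the measure $\mu_x$ is absolutely continuous on the set of energies where the cocycle is bounded. If $L(E,0)>0$ on an open interval, then no $\mu_x$ has an absolutely continuous part in that interval.
\end{lemma}

\begin{lemma}[\cite{DFLY,J}]\label{Luh}
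A cocycle that is not uniformly hyperbolic has a nonzero vector whose two-sided orbit is bounded. The Schr\"odinger cocycle is uniformly hyperbolic exactly when $E\notin\Sigma$.
\end{lemma}

\begin{theorem}[\cite{A3}]\label{Tglobal}
The function $y\mapsto L(\alpha,A(\cdot+iy))$ is convex and piecewise linear, with slopes in $2\pi\Z$. It is even if $A$ is real. When $L(\alpha,A)>0$, it is affine near $0$ if and only if $(\alpha,A)$ is uniformly hyperbolic. On the open set of uniformly hyperbolic cocycles, this slope is locally constant and $L$ is harmonic along holomorphic families.
\end{theorem}

\begin{lemma}\label{Lgrowth}
Let $E_0\in\sub$. There is $h>0$ such that for every $\delta>0$ we have $\|A_n\|_{3h}\le C_\delta e^{\delta n}$ for all $n\ge0$, all complex energies near $E_0$, and all real frequencies near $\alpha$.
\end{lemma}

Indeed, suppose $L(E_0,y)=0$ for $|y|\le3h$. For each such $y$, Furman's theorem \cite{F} gives an $n$ with $\sup_x\|A_n(x+iy)\|<e^{\delta n}$. This inequality is open in $(y,E,\alpha)$ and controls all iterates. Compactness in $y$ gives the lemma.

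\begin{lemma}[\cite{AMS}]\label{Lams}
Each $E\in\Sigma_{v,\alpha}$ lies within $C(v)|\alpha-p/q|^{1/2}$ of the spectrum of $H_{v,p/q,x}$ for some $x$.
\end{lemma}

Let $\omega$ be irrational, with continued fraction denominators $k_i$. Define $\mathcal Q(\omega,\eps)$ as the set of $t\in\R$ such that
\[
\|2k_it\|_\T>\eps\max\{k_{i+1}^{-1/4},k_i^{-1}\}\ \text{ for all }i,\qquad\text{and}\qquad\|2k_it\|_\T\not\to0 .
\]
This set is even and $\frac12$-periodic. The $k_i$ grow at least geometrically, and the second condition removes only a null set, by the Riemann--Lebesgue lemma. Therefore
\begin{equation}\label{Q}
|[0,\tfrac12]\setminus\mathcal Q(\omega,\eps)|\le C\eps\qquad\text{with an absolute constant }C.
\end{equation}

\begin{theorem}[{\cite[Theorem 1.3]{AFK}}]\label{Tafk}
For $\eps,h>0$ there is $\eps'>0$, independent of the irrational $\omega$, with the following property. Let $(\omega,A)$ be real, with $\|A-R_t\|_h<\eps'$ for some $t\in\R$ and $\rho(\omega,A)\in\mathcal Q(\omega,\eps)$. Then there are analytic maps $D:\T\to\SL(2,\R)$ and $\phi:\T\to\R$ such that $\|D-\mathrm{id}\|_0<\eps$ and $D(x+\omega)^{-1}A(x)D(x)=R_{\phi(x)}$.
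\end{theorem}

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}

We begin with a lemma on matrix functions. Estimates of this kind are due to Avila \cite{A2,A4}, and the argument by harmonic majorants is not new. We include it for completeness.

\begin{lemma}\label{Lnf}
Let $J$ be a $1$-periodic $2\times2$ matrix function, holomorphic near $|\Im z|\le h$ and real on $\R$. Suppose $\operatorname{tr}J=0$, $\det J=1$ and $\|J\|_h\le M$. Then there is a holomorphic $1$-periodic $B$ with values in $\SL(2,\C)$, such that $\|B\|_h\le CM^4$ and $B^{-1}JB=\pm R_{1/4}$. On $\T$ it is real and homotopic to a constant in $\SL(2,\R)$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}
The matrix $\Pi=\frac12(1-iJ)$ is a rank one projection onto $\ker(J-i)$, and $1\le\|\Pi\|\le M$. Holomorphic line bundles on an annulus are trivial. So $\Pi=uw^T$ with holomorphic periodic vectors $u,w$, and $\|u\|\|w\|=\|\Pi\|$.

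Let $\psi$ be the periodic harmonic function on $|\Im z|<h$ with boundary values $\ln\|u\|$. Both $\ln\|u\|$ and $\ln\|w\|$ are subharmonic, so $\ln\|u\|\le\psi$ and $\ln\|w\|\le\ln M-\psi$. Hence $\psi-\ln M\le\ln\|u\|\le\psi$. Up to a multiple of $\Im z$, the function $\psi$ is the real part of a periodic holomorphic function. After dividing $u$ by the exponential of that function, we have for some real $c$
\begin{equation}\label{u}
c\,\Im z-\ln M\le\ln\|u(z)\|\le c\,\Im z .
\end{equation}

The vector $u^*(z)=\overline{u(\bar z)}$ spans $\ker\Pi$. Thus
\[
|\det(u,u^*)|=\|u\|\|u^*\|/\|\Pi\|\ge M^{-3}.
\]
On $\R$ we also have $|\det(u,u^*)|\le2\|u\||u_2|$, so $|u_2|\ge1/(2M^2)$ there. Multiply $u$ by a suitable $e^{2\pi ikz}$ so that $u_2$ has winding number zero on $\T$. This only changes $c$ in (\ref{u}). The convex function $y\mapsto\int_\T\ln|u_2(x+iy)|\,dx$ now has zero derivative at $0$, which is therefore its minimum. It follows that $cy\ge-\ln(2M^2)$ for all $|y|<h$, and so $\|u\|_h\le2M^2$.

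Let $B_0$ have columns $(u+u^*)/2$ and $\pm(u-u^*)/2i$, with the sign chosen so that $\det B_0>0$ on $\R$. Then $B_0^{-1}JB_0=\mp R_{1/4}$ and $|\det B_0|\ge M^{-3}/2$. Take $B=B_0/\sqrt{\det B_0}$. Its second row has winding number zero on $\T$, so $B$ is homotopic to a constant.
\end{proof}

We now fix notation for the proofs of Theorems \ref{T1} and \ref{T2}. Fix $E_0\in\sub$, a number $\gamma>0$, and a sequence of convergents $p/q$ for which $\omega=q\alpha-p$ satisfies $|\omega|\le e^{-\gamma q}$. Such a sequence exists whenever $\gamma<\beta(\alpha)$. Take $h$ from Lemma \ref{Lgrowth} and put $\delta=\min\{\gamma,h\}/20$. Choose $r>0$ so that the bound of that lemma holds for complex $|E-E_0|\le4r$. Let $I_k=[E_0-kr,E_0+kr]$, and fix a smooth $0\le\chi\le1$ that equals $1$ on $I_1$ and is supported in $I_2$.

Let $0<\eps<1/100$. Constants $C$ do not depend on $\eps$, $q$ or $\theta$, while $C_\eps$ and $c_\eps$ may depend on $\eps$. We always take $q$ large in terms of $\eps$. The symbol $o(1)$ refers to $q\to\infty$ and is uniform in $\theta$.

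Fix $\theta$, write $\Delta(E)=\Delta(E,\theta)$, and let $\varphi(E)$ be the corresponding angle. With $\mathcal Q=\mathcal Q(\omega,\eps)$, define
\[
G=\{E\in I_3:|\Delta(E)|\le2\cos2\pi\eps\},\qquad Z=\{E\in G:q\rho(E)\in\mathcal Q\}.
\]
By Cauchy's estimates,
\begin{equation}\label{der}
\|\partial_E^j\tilde A_q\|_{3h}\le Ce^{\delta q}\qquad(E\in I_3,\ 0\le j\le3).
\end{equation}
The Fourier series of $\Delta(E,\cdot)$ contains only multiples of $q$. Hence for $E\in I_3$, $|\Im z|\le2h$ and $j=0,1$,
\begin{equation}\label{flat}
|\partial_E^j(\Delta(E,z)-\Delta(E))|\le Ce^{(\delta-2\pi h)q}\le Ce^{-100\delta q}.
\end{equation}

\begin{lemma}\label{Lconj}
For each $E\in G$ there are a sign $\sigma$ and a real analytic $B:\T\to\SL(2,\R)$, homotopic to a constant, such that $\tilde w_\pm(x,E)=B(x)\cdot(\mp i)$ and
\[
\|B(\cdot+\omega)^{-1}A_qB-R_{\sigma\varphi(E)}\|_h\le e^{-10\delta q}.
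\]
In particular $\|q\rho(E)-\sigma\varphi(E)\|_\T\le Ce^{-10\delta q}$.
\end{lemma}

\begin{proof}
By (\ref{flat}), $\Delta(E,z)=2\cos2\pi\Phi(z)$ near $|\Im z|\le2h$, where $\Phi$ is holomorphic and $\|\Phi-\varphi(E)\|_{2h}\le C_\eps e^{-100\delta q}$. Apply Lemma \ref{Lnf} on this strip to $J=(\tilde A_q-\cos2\pi\Phi)/\sin2\pi\Phi$. We get $B^{-1}\tilde A_qB=R_{\sigma\Phi}$ and $\|B\|_{2h}\le C_\eps e^{4\delta q}$. This identifies the fixed points of $\tilde A_q(x)$.

Telescoping the two products and using Lemma \ref{Lgrowth} gives $\|A_q-\tilde A_q\|_h\le Cq|\omega|e^{\delta q}$. Cauchy's estimate gives $\|B(\cdot+\omega)-B\|_h\le C_\eps|\omega|e^{4\delta q}$. So the total error is at most $C_\eps(qe^{(9\delta-\gamma)q}+e^{-100\delta q})\le e^{-10\delta q}$. The last claim follows from Section 2.2.
\end{proof}

\begin{lemma}\label{Lm}
The Schr\"odinger cocycle is bounded for $E\in Z$. For every $x\in\T$,
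\begin{equation}\label{close}
d(s_\pm(x,E),\tilde s_\pm(x,E))\le C\eps\qquad\text{for almost every }E\in Z.
\end{equation}
Consequently $e^{-C\eps}\tilde\mu_x\le\mu_x\le e^{C\eps}\tilde\mu_x$ on $Z$.
\end{lemma}

\begin{proof}
Let $E\in Z$. Theorem \ref{Tafk} applies to the conjugated cocycle of Lemma \ref{Lconj}. So $BD$ conjugates $(\omega,A_q)$ to $(\omega,R_\phi)$, with $\int\phi=q\rho(E)$ modulo $1$. This proves boundedness.

We claim that the only measurable invariant sections of $(\omega,R_\phi)$ in the Riemann sphere are $\pm i$. In the coordinate $\zeta=(w-i)/(w+i)$, such a section satisfies $\zeta(x+\omega)=e^{-4\pi i\phi(x)}\zeta(x)$. So $|\zeta|$ is constant almost everywhere. Suppose the constant is neither $0$ nor $\infty$. Then $\zeta(x+k_i\omega)/\zeta(x)\to1$ in measure. Also
\[
\sum_{j=0}^{k_i-1}\phi(x+j\omega)-k_i\int\phi\to0\quad\text{uniformly in }x.
\]
This is clear for trigonometric polynomials, and the Denjoy--Koksma inequality extends it to $C^1$ functions. We obtain $\|2k_iq\rho(E)\|_\T\to0$, which the definition of $\mathcal Q$ excludes. The claim follows.

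By Fubini's theorem, for almost every $E$ the boundary values $w_\pm(\cdot,E)$ are measurable invariant sections. They lie in the closed lower and upper half-planes. For almost every $E\in Z$ they therefore equal $B(x)D(x)\cdot(\mp i)$ for almost every $x$. Since $\|D-\mathrm{id}\|_0<\eps$, this proves (\ref{close}) for almost every $x$.

We pass to every $x$ by a weak limit, as in \cite{A1}. The functions $s_\pm(x,E)$ are bounded by $1$, and they are continuous in $x$ when $\Im E>0$. By the Poisson formula, their boundary values are weak-$*$ continuous in $x$ as elements of $L^\infty(\R)$. Condition (\ref{close}) says that $s_\pm(x,E)$ lies in a closed Euclidean disc whose center and radius are continuous on $\T\times G$. Such a condition passes to weak-$*$ limits.

The last assertion follows from Lemma \ref{Lac}, (\ref{dens}) and (\ref{harn}).
\end{proof}

\begin{lemma}\label{Lmass}
$\tilde\mu_\theta(I_2\setminus Z)\le C\eps+o(1)$.
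\end{lemma}

\begin{proof}
By (\ref{push}), $\tilde\mu_\theta(I_2\setminus G)\le8\eps$. On $G$, formulas (\ref{g}) and (\ref{gbar}) give $|\Theta|\ge c_\eps$ and $|\partial_E\Delta|\ge c_\eps$. With (\ref{flat}), this shows that $\bar g(x,E)=(1+o(1))\bar g(\theta,E)$ uniformly on $\T\times G$. Integrating the bound of Lemma \ref{Lm} over $x$, we get
\begin{equation}\label{N}
N(S)\le(1+C\eps)\int_S\bar g(\theta,E)\,dE\qquad\text{for Borel }S\subset Z .
\end{equation}

Divide $[\eps,\frac12-\eps]$ into intervals $\Gamma$ of a common length $\ell\in[\frac12e^{-2\delta q},e^{-2\delta q}]$. Let $Y$ be the preimage under $\varphi$ of one $\Gamma$ in one band, and suppose that $Y$ meets $I_2$. By (\ref{gbar}),
\[
|Y|\le4\pi\ell,\qquad\int_Y\bar g(\theta,E)\,dE=2\ell/q .
\]
In particular $Y\subset G$. By (\ref{der}), the ratio $g/\bar g=q|\Theta|/|\partial_E\Delta|$ at the phase $\theta$ varies on $Y$ by a factor at most $1+C_\eps\ell e^{\delta q}\le2$.

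By Lemma \ref{Lconj}, $q\rho(E)=k+\sigma\varphi(E)+O(e^{-10\delta q})$ on $Y$, with $k\in\Z$ and $\sigma=\pm1$. Different pairs $(k,\sigma)$ give values at least $2\eps$ apart, so by continuity the pair is constant on $Y$. Thus the interval $q\rho(Y)$ covers $k+\sigma\Gamma$ up to length $o(1)\ell$. Since $\mathcal Q$ is even and periodic,
\[
N(Y\cap Z)=\frac2q\,|q\rho(Y)\cap\mathcal Q|\ge\frac2q\big(|\Gamma\cap\mathcal Q|-o(1)\ell\big).
\]
Comparing with (\ref{N}) gives
\[
\frac{\tilde\mu_\theta(Y\setminus Z)}{\tilde\mu_\theta(Y)}\le2\,\frac{\int_{Y\setminus Z}\bar g(\theta,E)\,dE}{\int_Y\bar g(\theta,E)\,dE}\le\frac{2|\Gamma\setminus\mathcal Q|}{\ell}+C\eps+o(1).
\]
The right side does not depend on the band. By (\ref{push}), the intervals $Y$ belonging to one $\Gamma$ have total $\tilde\mu_\theta$-mass at most $4\ell$. We sum first over the bands and then over $\Gamma$, and (\ref{Q}) finishes the proof.
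\end{proof}

Now let $H$ be as in Theorem \ref{T1}. After a translation, which only changes $\theta$, we may assume that $V(n)=v(\theta+n\alpha)$ for $n\ge0$, and that $n_-\le-1$ in the half-line case. Let $\tilde H$ have potential $v(\theta+np/q)$ for $n\ge0$ and $V(n)$ for $n<0$. Denote the spectral measures of $H$ and $\tilde H$ by $\nu$ and $\tilde\nu$. The two operators have the same function $s_-$, and their functions $s_+$ are $s_+(\theta,\cdot)$ and $\tilde s_+(\theta,\cdot)$.

\begin{lemma}\label{Ledge}
For $0<t\le\frac14$ we have $\tilde\nu\{E:\ ||\Delta(E)|-2|\le t^2\}\le Ct$.
\end{lemma}

\begin{proof}
Let $T=\Delta(\tilde H)$. The vector $Te_n$ involves the potential only at sites within distance $q-1$ of $n$. So (\ref{magic}) gives $Te_n=e_{n+q}+e_{n-q}$ for $n\ge q-1$. Fix $j\in\{-1,0\}$ and put $f_k=e_{kq+j}$. For real $0<|w|<1$,
\[
(T-w-w^{-1})\sum_{k\ge1}w^kf_k=wf_0-f_1 .
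\]
Let $\Pi$ be the spectral projection of $T$ onto $[2-t^2,2+t^2]$. For $w=1-t$ and $w=1-2t$ we have $|w+w^{-1}-2|\le8t^2$ and $1-w^2\ge t$. Hence $\|\Pi(wf_0-f_1)\|\le9t^{3/2}$ for both values. Subtracting gives $\|\Pi f_0\|\le18t^{1/2}$. Replacing $w$ by $-w$ treats the interval around $-2$.
\end{proof}

\begin{lemma}\label{Lweak}
If $f\in C^3$ is supported in $I_2$, then $|\int f\,d\nu-\int f\,d\tilde\nu|\le Ce^{-\gamma q}\|f\|_{C^3}$. The same holds for $\mu_\theta$ and $\tilde\mu_\theta$.
\end{lemma}

\begin{proof}
In both cases the two potentials differ at the site $n$ by at most $Ce^{-\gamma q}|n|$. Let $X$ be multiplication by $n$. Since $\|[X,\tilde H]\|\le2$, we have $\|Xe^{it\tilde H}e_j\|\le1+2|t|$ for $j\in\{-1,0\}$. Duhamel's formula then gives
\[
\|(e^{itH}-e^{it\tilde H})e_j\|\le Ce^{-\gamma q}(1+t^2).
\]
Integrate against $\hat f$ and use $\int(1+t^2)|\hat f(t)|\,dt\le C\|f\|_{C^3}$.
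\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
Put $t=2\pi\eps$. Choose a smooth $0\le F\le1$, independent of $q$, with $F(x)=1$ for $|x|\le2+t^2/2$ and $F(x)=0$ for $|x|\ge2+t^2$. Let $f(E)=\chi(E)F(\Delta(E))$.

By Lemma \ref{Lams}, (\ref{der}) and (\ref{flat}), we have $|\Delta|\le2+o(1)$ on $\Sigma\cap I_1$. So $f=1$ there. By (\ref{der}), $\|f\|_{C^3}\le C_\eps e^{3\delta q}$, and Lemma \ref{Lweak} gives $\int f\,d\nu=\int f\,d\tilde\nu+o(1)$.

Near each point of $G$, the modulus $|\tilde s_+|$ stays away from $1$, so the Borel transform of $\tilde\nu$ is bounded there. Hence $\tilde\nu$ is absolutely continuous on $G$, and by (\ref{g}) its density satisfies
\begin{equation}\label{dom}
P(\tilde s_+s_-)\le\frac1\pi\,\frac{1+|\tilde s_+|}{1-|\tilde s_+|}\le2g(\theta,E).
\end{equation}
By (\ref{dens}), (\ref{harn}) and (\ref{close}), $\nu_{\rm ac}\ge e^{-C\eps}\tilde\nu$ on $Z$. Therefore the singular part of $\nu$ satisfies
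\[
\nu_{\rm s}(\Sigma\cap I_1)\le\int f\,d\nu-\int_Zf\,d\nu_{\rm ac}\le\int_{\R\setminus Z}f\,d\tilde\nu+C\eps+o(1).
\]
If $E\notin Z$ and $f(E)\ne0$, then either $||\Delta(E)|-2|\le t^2$ or $E\in(G\cap I_2)\setminus Z$. The first set has $\tilde\nu$-mass at most $C\eps$, by Lemma \ref{Ledge}. The second has $\tilde\nu$-mass at most $C\eps+o(1)$, by (\ref{dom}) and Lemma \ref{Lmass}.

Letting $q\to\infty$ and then $\eps\to0$, we get $\nu_{\rm s}(\Sigma\cap I_1)=0$. Countably many such intervals $I_1$ cover $\sub$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Lemma \ref{Lm} gives $|\mu_\theta-\tilde\mu_\theta|(Z)\le C\eps$, and Lemma \ref{Lmass} gives $\tilde\mu_\theta(I_2\setminus Z)\le C\eps+o(1)$. With Lemma \ref{Lweak} for $f=\chi$, these imply
\[
\mu_\theta(I_1\setminus Z)\le\int\chi\,d\mu_\theta-\int_Z\chi\,d\mu_\theta\le\int_{\R\setminus Z}\chi\,d\tilde\mu_\theta+C\eps+o(1)\le C\eps+o(1).
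\]
So $|\mu_\theta-\tilde\mu_\theta|(I_1)\le C\eps+o(1)$, uniformly in $\theta$. Since $\eps$ is arbitrary, it remains to cover $\mathcal K$ by the interiors of finitely many intervals $I_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
We use the quantization of slopes as in \cite{A3}. Put $a=|\lambda|\osc_hv$ and choose $0<t<2\pi h$ with $a<4\sinh^2(t/2)$. Any $E\in\Sigma_{\lambda v,\alpha}$ can be written as $E'+\lambda v(x_0)$ with $|E'|\le2$ and $x_0\in\R$. At a phase $z$ with $|\Im z|<h$, the eigenvalue equation becomes
\[
u_{n+1}+u_{n-1}-E'u_n=W_nu_n,\qquad|W_n|\le a .
\]
If $|u_{-1}|,|u_0|\le1$, variation of constants gives
\[
|u_n|\le2n+1+a\sum_{k=0}^{n-1}(n-k)|u_k| .
\]
Since $a\sum_{j\ge1}je^{-tj}=a/(4\sinh^2(t/2))<1$, induction yields $|u_n|\le Ce^{tn}$. Thus $L(E,y)\le t<2\pi h$ for $|y|<h$.

By Theorem \ref{Tglobal}, either $L(E,y)\ge2\pi|y|$ for all $|y|<h$, or $L(E,\cdot)$ is constant near $0$. The first case has just been excluded. In the second case the constant is $0$, because the cocycle is not uniformly hyperbolic (Lemma \ref{Luh}). So $E$ is subcritical, and Theorem \ref{T1} applies.
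\end{proof}

\section{Proof of Theorem \ref{T4}}

We first build a potential with an exponentially thin piece of spectrum at $E=2$, by prescribing a positive solution. We then add a tiny cosine of high frequency, which acts on this piece like a large coupling.

Let $c_0>0$ be a small absolute constant. Let $\omega\in(0,c_0)$ be irrational, and let
\begin{equation}\label{M}
3\ln(1/\omega)\le M\le c_0/\omega,\qquad b=e^{-M}.
\end{equation}
By Dirichlet's theorem there is an integer $1\le K\le100/\omega$ with $\|K\omega\|_\T\le\omega/100$. The integer nearest to $K\omega$ cannot be $0$, so $K\ge1/(2\omega)$. Define
\[
\Psi(z)=e^{M\cos2\pi z},\qquad v_0(z)=2-\frac{\Psi(z+\omega)+\Psi(z-\omega)}{\Psi(z)},
\]
\[
v_1(z)=v_0(z)+2b\cos2\pi Kz .
\]

Fix a real $E$ with $|E-2|\le3b$. For $\tau\in\C$ and $x,y\in\R$, put $x_n=x+n\omega$ and $z_n=x_n+iy$, and consider
\[
(\mathcal Hu)_n=u_{n+1}+u_{n-1}+(v_0(z_n)-2+U_n)u_n,
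\]
\[
U_n=be^{-2\pi iKz_n}+\tau\big(be^{2\pi iKz_n}+2-E\big).
\]
For $\tau=1$ and $y=0$, this operator is $H_{v_1,\omega,x}-E$. Let $y_1=1/(2K)$, so that $y_1\le\omega$.

\begin{lemma}\label{Lwell}
The cocycle of the equation $\mathcal Hu=0$ is uniformly hyperbolic if $y=y_1$ and $|\tau|\le2$. The same holds if $\tau=0$ and $-3y_1\le y\le y_1$.
\end{lemma}

\begin{proof}
Put $a=be^{2\pi Ky}\in[e^{-3\pi}b,e^\pi b]$. In both cases $U_n=ae^{-2\pi iKx_n}(1+\xi_n)$ with $|\xi_n|\le\frac12$. It suffices to show that
\begin{equation}\label{below}
\|\mathcal Hu\|\ge\tfrac1{10}a\|u\|\qquad\text{for all }x\text{ and all finitely supported }u .
\end{equation}
Indeed, applying (\ref{below}) to truncations of a bounded solution shows first that the solution is in $\ell^2$, and then that it vanishes. Lemma \ref{Luh} then gives uniform hyperbolicity.

Let $\psi_n=\Psi(z_n)e^{-M\cosh2\pi y}$ and $c_n=\psi_n\psi_{n+1}$. Split $\Z$ into the cells $\mathcal C_j=\{n:j-\frac12\le x_n<j+\frac12\}$, each of which has at most $2/\omega$ sites. For small $c_0$, the explicit form of $\Psi$ gives three facts.
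\begin{enumerate}
\item[(a)] $|\arg\psi_n|\le M\sinh(6\pi\omega)\le1/20$ for all $n$.
\item[(b)] On $\mathcal C_j$, the modulus $|\psi_n|$ has its maximum at a site $n_j$, decreases away from that site, and $|\psi_{n_j}|\ge\frac12$.
\item[(c)] $|c_n|\le e^{-3M}$ if $n$ and $n+1$ lie in different cells.
\end{enumerate}
On a cell, $Kx_n$ varies by at most $1/100$ modulo $1$. So the arguments of $U_n\psi_n^2$ stay within $\frac{2\pi}{100}+\frac\pi6+\frac1{10}<0.7$ of a fixed direction. As $|U_n|\ge a/2$, it follows that
\begin{equation}\label{sector}
\Big|\sum_{n\in\mathcal C_j}U_n\psi_n^2\Big|\ge\frac a3\sum_{n\in\mathcal C_j}|\psi_n|^2 .
\end{equation}

Suppose that $\|u\|=1$ and that $f=\mathcal Hu$ has $\|f\|<a/10$. Write $u_n=\psi_n\phi_n$ and $\nabla_n=\phi_{n+1}-\phi_n$. By the definition of $v_0$,
\begin{equation}\label{gs}
\psi_nf_n=c_n\nabla_n-c_{n-1}\nabla_{n-1}+U_n\psi_n^2\phi_n .
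\end{equation}
Multiply by $\bar\phi_n$ and sum over $n$. Since $\Re c_n\ge|c_n|/2$ by (a), we get
\[
\mathcal E:=\sum_n|c_n||\nabla_n|^2\le2\big(\tfrac32a+\tfrac1{10}a\big)\le4a .
\]
Define $u'_n=\psi_n\phi_{n_j}$ for $n\in\mathcal C_j$. By (b), $|c_k|\ge|\psi_n|^2$ for every bond $(k,k+1)$ between $n$ and $n_j$. The Cauchy--Schwarz inequality and (\ref{M}) give
\[
\|u-u'\|^2\le(2/\omega)^2\mathcal E\le C\omega .
\]

Next sum (\ref{gs}) over one cell. The difference terms telescope to two boundary terms, so
\[
\phi_{n_j}\sum_{\mathcal C_j}U_n\psi_n^2=\sum_{\mathcal C_j}\psi_nf_n-\sum_{\mathcal C_j}U_n\psi_n(u_n-u_n')-(\text{boundary terms}).
\]
By (c), each boundary term $c_n\nabla_n$ has modulus at most $e^{-3M/2}|c_n|^{1/2}|\nabla_n|$. Divide by $\|\psi\|_{\ell^2(\mathcal C_j)}\ge\frac12$, use (\ref{sector}), and take the $\ell^2$ norm in $j$. This gives
\[
\tfrac13a\|u'\|\le\|f\|+\tfrac32a\|u-u'\|+4e^{-3M/2}\mathcal E^{1/2}.
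\]
Hence $\|u'\|\le\frac3{10}+C\sqrt\omega$, and so $\|u\|\le\frac3{10}+C\sqrt\omega<1$. This contradiction proves (\ref{below}).
\end{proof}

\begin{lemma}\label{Lsing}
The potential $v_1$ is singular at $\omega$.
\end{lemma}

\begin{proof}
The argument is a variant of Herman's subharmonicity method \cite{H}. Let $\mathcal L(\tau,y)$ be the Lyapunov exponent of $\mathcal Hu=0$. The parameter set in Lemma \ref{Lwell} is connected. By Theorem \ref{Tglobal}, $\partial_y\mathcal L$ has a constant value $s$ on it. Therefore
\[
\mathcal L(0,y_1)=\mathcal L(0,-3y_1)+4sy_1\ge4sy_1 .
\]
The function $\mathcal L(\cdot,y_1)$ is positive and harmonic in $|\tau|<2$. Harnack's inequality gives $\mathcal L(1,y_1)\ge\frac13\mathcal L(0,y_1)$. By convexity in $y$,
\[
\mathcal L(1,0)\ge\mathcal L(1,y_1)-sy_1\ge\big(\tfrac13-\tfrac14\big)\mathcal L(0,y_1)>0 .
\]
So the Lyapunov exponent of $v_1$ is positive for all $|E-2|\le3b$.

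The sequence $\Psi(x+n\omega)$ is a bounded solution for $v_0$ at energy $2$, so $2\in\Sigma_{v_0,\omega}$. Since $\|v_1-v_0\|_0=2b$, the set $\Sigma_{v_1,\omega}$ meets $(2-3b,2+3b)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T4}]
Let $q\ge1$ be an integer, and put
\[
\omega=\|q\alpha\|_\T,\qquad M=\Lambda(100q/\omega)+3\ln(1/\omega),\qquad\eta=M\omega e^{\Lambda(q)}.
\]
Suppose that $\omega<c_0$ and $\eta\le c_0$. Then (\ref{M}) holds, and we take $v(x)=v_1(qx)$. Since $v_1$ is even, $H_{v,\alpha,\theta}=H_{v_1,\omega,\pm q\theta}$. By Lemma \ref{Lsing}, $v$ is singular at $\alpha$.

To estimate $v$, write $v_0(qx)=2-e^{g_+}-e^{g_-}$, where
\[
g_\pm=M\big(\cos2\pi(qx\pm\omega)-\cos2\pi qx\big).
\]
Then $\|g_\pm\|_\Lambda\le2\pi\eta$ and $\|g_++g_-\|_\Lambda\le4\pi^2M\omega^2e^{\Lambda(q)}\le4\pi^2\eta^2$. The norm is submultiplicative because $\Lambda$ is subadditive. Expanding the exponentials, we obtain
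\begin{equation}\label{norm}
\|v\|_\Lambda\le C\eta^2+2be^{\Lambda(Kq)}\le C\eta^2+2\omega^3 .
\end{equation}

For (i), take $q=q_n$ along a subsequence realizing the upper limit. Then $\omega<1/q_{n+1}$, and $\eta\le C_{r,\kappa}\,q^\kappa\omega^{1-\kappa}e^{rq^\kappa}\to0$.

For (ii), take $q=1$ and $\omega=\alpha$. Then $\eta\to0$ as $\alpha\to0$, because $\Lambda(k)=o(k)$.

For (iii), take $q=1$, $\omega=\alpha$ and $\Lambda(k)=2\pi hk$. As $\alpha\to0$, we have $\eta\to200\pi he^{2\pi h}$, which is less than $c_0$ for small $h$. For small $\alpha$, (\ref{norm}) then gives $\osc_hv\le2\|v\|_\Lambda\le Ch^2$.
\end{proof}

\end{document}
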